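\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\lap}{\lessapprox}
\newcommand{\pair}[1]{\langle\!\langle #1\rangle\!\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Failure of uniform inviscid damping]{Failure of uniform nonlinear inviscid damping near monotone shear flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

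\begin{abstract}
We prove that, among real analytic monotone shear flows in a periodic channel, the linear inviscid damping estimate survives in the Euler equations only for the Couette flows. Near every other such flow we find arbitrarily small Gevrey perturbations, supported away from the walls, whose vertical velocity exceeds the linear bound by almost a full power of time. Hence the support assumption on $b''$ in the theorems of Ionescu--Jia and Masmoudi--Zhao cannot be dropped.
\end{abstract}

\maketitle

\section{Introduction}

Orr \cite{Orr} observed that a shear flow of an ideal fluid can damp a disturbance by mixing its vorticity. For a spectrally stable monotone flow $(b(y),0)$ in a periodic channel, the linear theory of this effect is well developed. After the work of Zillinger \cite{Z1} near the Couette flow, Wei, Zhang and Zhao \cite{WZZ} proved that the vertical velocity decays like $t^{-2}$. Jia \cite{Jia} obtained pointwise asymptotics, which display explicit waves travelling with the speeds of the two walls. These results need no assumption on the support of $b''$.

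The nonlinear theory started with the theorem of Bedrossian and Masmoudi \cite{BM} on Gevrey perturbations of the Couette flow in $\T\times\R$. Ionescu and Jia \cite{IJ1} treated the channel, for vorticity supported away from the walls, and He, Iyer and Zhao \cite{HIZ} recently allowed vorticity that vanishes there to infinite order. For spectrally stable monotone flows, Ionescu and Jia \cite{IJ2} and Masmoudi and Zhao \cite{MZ} proved nonlinear damping when the perturbation {\it and} $b''$ are supported away from the walls. The counterexamples of Lin and Zeng \cite{LZ} and of Deng and Masmoudi \cite{DM} concern perturbations that are rougher than these theorems allow.

The assumption on $b''$ excludes every analytic profile that is not affine, including the Couette--Poiseuille flows. Without it the vorticity profile becomes singular at the walls, already in the linear problem \cite{Z2,Jia}, so the known proofs do not apply. In the linear problem this singularity does no harm to the decay of the velocity. The purpose of this paper is to show that in the nonlinear problem it does.

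\subsection{Equations and the main result}
Write $\{f,g\}=\partial_xf\,\partial_yg-\partial_yf\,\partial_xg$. Perturbations of $(b(y),0)$ in $\T\times[-1,1]$ satisfy
\begin{equation}\label{Eu}
\partial_t\omega+b\,\partial_x\omega-b''\partial_x\psi+\{\psi,\omega\}=0,\qquad \Delta\psi=\omega,\qquad\psi|_{y=\pm1}=0,
\end{equation}
and $(u^x,u^y)=(-\partial_y\psi,\partial_x\psi)$. For $f$ supported in the interior, $\|f\|_{\mathcal G^{\lambda,s}}$ is the $L^2$ norm of $e^{\lambda\langle\nabla\rangle^s}f$ on $\T\times\R$. The estimate in question is
\begin{equation}\label{damp}
\|u^y(t)\|_{L^2}\le C\langle t\rangle^{-2}\|\omega_0\|_{\mathcal G^{\lambda,s}}\qquad\text{for all $t\ge0$ and all small }\omega_0.
\end{equation}

\begin{theorem}\label{thm}
Let $b$ be real analytic on $[-1,1]$, with $b'>0$ and $b''\not\equiv0$. Let $\mathcal U$ be a neighborhood of the point $y_0$ where $2b(y_0)=b(1)+b(-1)$, and let $s,\alpha\in(0,1)$, $\lambda>0$. For every sufficiently small $\epsilon_*>0$ there is a real $\omega_0\in C_c^\infty(\T\times\mathcal U)$ with
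$$\int\omega_0\,dxdy=0,\qquad\|\omega_0\|_{\mathcal G^{\lambda,s}}\le\epsilon_*,$$
such that the solution of \eqref{Eu} satisfies, at some time $t_*\in[\epsilon_*^{-1},\epsilon_*^{-1-\alpha}]$,
\begin{equation}\label{main}
\|u^y(t_*)\|_{L^2}\ge\epsilon_*^{\alpha}\,t_*^{-2}.
\end{equation}
\end{theorem}

\begin{remark}
For affine $b$, the bound \eqref{damp} holds with $s=1/2$ for data of mean zero supported in any fixed interior strip \cite{IJ1}. Thus an analytic monotone flow obeys \eqref{damp} for such data if and only if it is affine. The theorem needs no spectral assumption. It applies for instance to $b=y+y^2/4$, which has no inflection point and for which the linearized flow obeys \eqref{damp}.
\end{remark}

\begin{remark}
The theorem also rules out every bound $\|u^y(t)\|_{L^2}\le C\epsilon_*\langle t\rangle^{-1-\gamma}$ or $\|u^y(t)\|_{L^2}\le C\epsilon_*^\gamma\langle t\rangle^{-2}$ with $\gamma>0$. It is a statement about uniform estimates. The data depend on $\epsilon_*$, and we do not prove that an individual solution fails to converge to a shear flow as $t\to\infty$.
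\end{remark}

\subsection{Main idea of proof}
Since $b''$ is not flat at the walls, a disturbance with horizontal frequency $K$ emits two waves with speeds $b(\pm1)$ and algebraically decaying amplitudes. Neither wave has a critical layer in the interior. Their product travels with the average speed $b(y_0)$, and so it has one. This is a secondary resonance of the kind familiar in Hamiltonian dynamics \cite{Ch}. We place near $y_0$ a second disturbance of size $\epsilon$, already slightly mixed so that it does not feel the walls. It amplifies the resonant wave through a chain of echoes, the mechanism studied in \cite{BM,DM,DZ}. With $K\approx\log T$ and $\epsilon T=A\log T$, the gain by time $T$ is an arbitrarily large power of $T$.

Section \ref{S2} bounds the growth of the linearized flow, using a ghost weight as in \cite{Al,Z1}. Section \ref{S3} describes the wall waves through the singularities of the generalized eigenfunctions, following the point of view of \cite{WZZ,Jia} and using the good derivative of \cite{JiaG}. Section \ref{S4} constructs the echo chain for the adjoint equation, and Section \ref{S5} pairs it with the two waves. In Section \ref{S6} we pass to the nonlinear solution by a high order expansion in the spirit of Grenier \cite{Gr}. We do not know which term of this expansion is the largest, and the argument is arranged so that this does not matter.

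\subsection{Parameters and notation}
Put $v=b(y)$, $v_\pm=b(\pm1)$, $c_0=b(y_0)$ and $I_j=\{y:|v-c_0|\le jw\}$, where $w\le(v_+-v_-)/40$ is so small that $I_2\subset\mathcal U$. Let $m_\pm<\infty$ be the order of vanishing of $b''$ at $\pm1$, and set
$$p_\pm=-m_\pm-3,\qquad M=-p_+-p_-.$$
Fix $1<\sigma<\sigma'<1/s$. Fix $\beta,G\ge0$ whose $n$th derivatives are bounded by $C^{n+1}(n!)^\sigma$, with ${\rm supp}\,\beta\subset I_1$, $\beta(y_0)=1$, ${\rm supp}\,G\subset I_2\setminus I_1$ and $G\not\equiv0$. We choose, in this order, a large integer $\ell$, a small $\kappa$, a large $A$, and large integers $J$ and $N$. We then let $T\to\infty$, with
$$\epsilon=AT^{-1}\log T,\qquad K=\ell\lfloor\kappa\log T\rfloor,\qquad T_0=(\log T)^{\sigma'}.$$
We solve \eqref{Eu} on $[T_0,T]$, in the class of functions with period $2\pi/\ell$ in $x$.

Constants in $\lesssim$ and $O(1)$ are independent of $T$. We write $X\lap Y$ if $X\lesssim T^\varsigma Y$ for every $\varsigma>0$. Constants $C,c$ in exponents depend only on $b,\beta,G,\ell$, and $C_A$ may also depend on $\kappa$ and $A$. A quantity is {\it negligible} if, for each prescribed $n$, it is $O(T^{-n})$ once $N$ is large. The cutoff $\chi_0$ equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. A function has {\it phase speeds} in a set if its $k$th Fourier mode is a superposition of $e^{ik(x-ct)}$ with $c$ in that set. The vector field
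$$\D=\partial_v+t\partial_x,\qquad\partial_v=(b')^{-1}\partial_y,$$
commutes with $\partial_t+b\partial_x$, and $\{f,g\}=b'(\partial_xf\,\D g-\D f\,\partial_xg)$. We put $\partial=(\partial_x,t^{-1}\D)$ and $\|f\|_r=\sum_{|\gamma|\le r}\|\partial^\gamma f\|_{L^2}$.

\section{Boundedness of the linearized flow}\label{S2}

Let $F=2\beta(y)\cos(\ell(x-tv))$. The next lemma is proved in the appendix.

\begin{lemma}\label{bg}
There is a real function $\bar\psi$, supported in $\T\times I_1$, such that $\bar\psi$ and $\bar\omega=\Delta\bar\psi$ are sums of $O(1)$ functions $e^{il(x-tv)}a(t,y)$, $l\in\ell\mathbb Z$, with the following properties for $t\ge T_0$. The amplitudes of $\bar\psi$ satisfy $|\partial_t^i\partial_y^ja|\lesssim\epsilon t^{-2-i}$, and those of $\bar\omega-\epsilon F$ satisfy $|\partial_t^i\partial_y^ja|\lesssim\epsilon t^{-1-i}$. The function $\bar\omega$ solves \eqref{Eu} up to an error $O(\epsilon^N)$ in each norm $\|\cdot\|_r$, and $\|\bar\omega(T_0)\|_{\mathcal G^{\lambda,s}}\lap\epsilon$.
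\end{lemma}

Set $\Omega=-b'+\bar\omega$, $\bar D=\partial_t+b\partial_x+\{\bar\psi,\cdot\}$, and, with $\psi=\Delta^{-1}f$,
$$\cL f=\bar Df+\{\psi,\Omega\},\qquad\cL_0f=(\partial_t+b\partial_x)f-b''\partial_x\psi+\{\psi,\epsilon F\}.$$
For a Fourier mode $f_k(y)$, let $\hat f_k(\xi)$ be the Fourier transform in $v$ of $f_k/\sqrt{b'}$, extended by zero. Let $\|u\|_{1,k}^2=\|u'\|_{L^2}^2+k^2\|u\|^2_{L^2}$. By duality, $\|\psi_k\|_{1,k}\lesssim\|\langle k,\xi\rangle^{-1}\hat f_k\|_{L^2}$. Define
$$\fD_r(f)^2=\sum_{k\ne0}|k|^{2r+1}\int\frac{|\hat f_k|^2}{k^2+\xi^2}\,d\xi,\qquad\cN_r(f)=\sup_{[T_0,T]}\|f\|_r+\|\fD_r(f)\|_{L^2[T_0,T]}.$$
We write $f\prec Y$ if $\cN_r(f)\lap Y$ for every $r$. We shall use the inequality $\cN_r\lesssim\cN_0^{1-r/R}\cN_R^{r/R}$.

We have $\|\psi_k\|_\infty\lesssim|k|^{-1/2}\|\psi_k\|_{1,k}$ and $\|\partial_y\psi_k\|_\infty\lesssim\|f_k\|_{L^2}$. Using $\partial_y^2\psi=f-\partial_x^2\psi$ for the higher derivatives, we obtain
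\begin{equation}\label{ell}
\sum_{1\le|\gamma|\le r+1}\|\partial^\gamma\psi\|_{L^\infty_yL^2_x}\lesssim\fD_r(f)+t^{-1}\|f\|_r,\qquad\|\partial\psi\|_{r+1}\lesssim\|\langle\partial_x\rangle^{r}f\|_0+t^{-2}\|f\|_{r}.
\end{equation}
Hence $\|\{\psi,g\}\|_r\lesssim(t\,\fD_r(f)+\|f\|_r)\|g\|_{r+2}$. For any time weight $\Theta>0$, it follows that
\begin{equation}\label{bil}
\int_{T_0}^T\Theta\|\{\Delta^{-1}f,g\}\|_r\,dt\lesssim T^{3/2}\min\big\{\cN_r(\Theta f)\cN_{r+2}(g),\ \cN_r(f)\cN_{r+2}(\Theta g)\big\}.
\end{equation}
In the same way, by Lemma \ref{bg},
\begin{equation}\label{pert}
\int\Theta\|\{\psi,\bar\omega-\epsilon F\}\|_r\,dt\lap T^{-1/2}\cN_r(\Theta f),\qquad\int\Theta\|\{\bar\psi,f\}\|_r\,dt\lap T^{-1}\cN_{r+1}(\Theta f).
\end{equation}

\begin{lemma}\label{ghost}
If $\ell$ is large, there is $C_*=C_*(b,\beta,\ell)\ge1$ such that the following holds with $\Theta=t^{-C_*}e^{-C_*\epsilon t}$. Suppose $\cL_0f+\{\psi_*,f\}=S$, where $\psi_*$ is real, vanishes at the walls, and $\int t\|\partial\psi_*\|_\infty dt\le T^{-\gamma}$ for some fixed $\gamma>0$. Then
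$$\cN_0(\Theta f)\lap\|f(T_0)\|_0+\int\Theta\|S\|_0\,dt.$$
If $\psi_*=0$, the same bound holds with $\langle\partial_x\rangle^r$ applied to $f$ and $S$, for every $r$.
\end{lemma}

\begin{proof}
{\bf Step 1.} Let $C_0$ be large, $\Lambda=C_0\epsilon+1/t$, $L=C_0\epsilon T+1$ and $\nu_k=L/(L+|k|)$. For $j\in\{0,\pm\ell\}$ with $k+j\ne0$, let $\tau_j=(\xi-jt)/(k+j)$. Define
$$\mathfrak m=1+\frac L{1+|k|+\Lambda|\xi|},\qquad\mathcal A^2=\mathfrak m^2\,(r+|k|)^{2r}\exp\Big(\nu_k\sum_j\chi_0(\Lambda\tau_j)\arctan\tau_j\Big),$$
with $(r+|k|)^{2r}=1$ if $r=0$. Put
$$E=\sum_k\|\mathcal A\hat f_k\|^2,\qquad H=\sum_{k,j}\nu_k\|\langle\tau_j\rangle^{-1}\mathcal A\hat f_k\|^2.$$
Then $H\gtrsim\fD_0(\langle\partial_x\rangle^rf)^2$. Since $(\partial_t-k\partial_\xi)\tau_j=-1$, the free transport contributes at most $C\Lambda E-H$ to $dE/dt$. The factor $(r+|k|)^r$ changes by at most $e^\ell$ between neighboring modes, so the constants below do not depend on $r$.

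{\bf Step 2.} For $k\ne0$, $\tau=\xi/k$ and $l=\pm\ell$ we have
\begin{equation}\label{mm}
\frac{1+L/|k|}{\langle\Lambda\tau\rangle}\lesssim\mathfrak m(k,\xi)\le1+\frac L{|k|},\qquad\mathfrak m(k+l,\xi-lt)\lesssim\langle\Lambda\tau\rangle\Big(1+\frac L{|k|+\Lambda t}\Big).
\end{equation}
Also $\langle\tau\rangle^{-1}\langle\Lambda\tau\rangle\lesssim\langle\tau\rangle^{-1}+\Lambda$, and multiplication by a smooth function is bounded in $\|\cdot\|_{1,k}$. So the term $b''\partial_x\psi$ contributes at most
$$C\sum_{k\neq0}|k|^{-1}\big\|(\langle\tau\rangle^{-1}+\Lambda)\mathcal A\hat f_k\big\|^2\le C(\ell^{-1}+L^{-1})(H+\Lambda^2E),$$
with $C$ independent of $\ell$. We fix $\ell$ so that $C/\ell\le1/8$. Next,
\begin{equation}\label{react}
\{\psi_ke^{ikx},\beta e^{il(x-tv)}\}=e^{i(k+l)x-iltv}\big[kl\,t\,b'\beta\psi_k+O(|k\psi_k|+|\partial_y\psi_k|)\big].
\end{equation}
The second part contributes $O(\epsilon E)$, because $(1+L/\langle k\rangle)\langle k,\xi\rangle^{-1}\lesssim\mathfrak m(k,\xi)$. The first part sends the frequency $(k,\xi)$ to $(k+l,\xi-lt)$, where $\tau_{-l}$ equals $\xi/k$. By \eqref{mm} and the inequality
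$$\frac{\epsilon t}{|k|}\cdot\frac{1+L/(|k|+\Lambda t)}{1+L/|k|}\le\frac{2\epsilon t}{|k|+\Lambda t}\le\frac{2\nu_k}{C_0},$$
it contributes at most $CC_0^{-1}(H+\Lambda^2E)$. We fix $C_0$ so that $C/C_0\le1/8$.

{\bf Step 3.} Let $r=0$. Since $\{\psi_*,\cdot\}$ is skew-adjoint, we may replace $\mathcal A^2$ by $\mathcal A^2-1$ in its contribution. From the definitions, $|\mathcal A^2-1|(1+|k|+|\xi|/t)\lesssim L^3$. Moreover $\{\psi_*,f\}=b'[\D(f\partial_x\psi_*)-\partial_x(f\D\psi_*)]$, also for the extension by zero, since $\partial_x\psi_*=0$ at the walls. So this term contributes $O(L^3t\|\partial\psi_*\|_\infty E)$. Altogether,
$$\frac{dE}{dt}+\frac H2\le C\big(\Lambda+L^3t\|\partial\psi_*\|_\infty\big)E+CL\,E^{1/2}\|(r+|\partial_x|)^rS\|_0.$$
Since $L\lap1$, Gronwall's inequality proves the lemma.
\end{proof}

From now on $\Theta$ is the weight of Lemma \ref{ghost}. Note that $\Theta\ge T^{-C_A}$ on $[T_0,T]$.

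\begin{lemma}\label{tame}
{\rm(i)} Let $g\prec T^{-3/2-\gamma}$ be real, with $\gamma>0$, and let $\cL_*$ be the linearization of \eqref{Eu} at $\bar\omega+g$. If $\cL_*f=S$, then
$$\sup_t\|f\|_r\lesssim T^{C_{A,r}}\Big(\|f(T_0)\|_r+\int\|S\|_r\,dt\Big).$$
{\rm(ii)} If $\cL f=S$ and $\|f(T_0)\|_r+\int\Theta\|S\|_r\,dt\lap Y$ for all $r$, then $\Theta f\prec Y$.
\end{lemma}

\begin{proof}
(i) Let $\psi_*=\bar\psi+\Delta^{-1}g$. By \eqref{ell}, $\int t\|\partial^{\gamma'}\psi_*\|_\infty dt\lap T^{-1}+T^{-\gamma}$ for each multi-index $\gamma'\neq0$. For $r=0$ we apply Lemma \ref{ghost}, and absorb $\{\psi,\bar\omega+g-\epsilon F\}$ by \eqref{bil} and \eqref{pert}. For $r\ge1$, the usual energy estimate and \eqref{ell} give
$$\frac d{dt}\|f\|_r\le a(t)\|f\|_r+CT\|f\|_{r-1}+\|S\|_r,\qquad\int a\,dt\lesssim1,$$
and we induct on $r$.

(ii) Consider $\cL_0$ first. Lemma \ref{ghost} bounds all $x$ derivatives. By \eqref{ell},
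$$\frac d{dt}\|f\|_r\lap\|S\|_r+\|\langle\partial_x\rangle^rf\|_0+t^{-2}\|f\|_{r-1},$$
so $\cN_r(\Theta f)\lap TY$ for all $r$. Interpolation with $\cN_0(\Theta f)\lap Y$ gives $\Theta f\prec Y$. For $\cL$ we iterate this result, treating $\cL-\cL_0$ as a source. By \eqref{pert}, each iteration gains $T^{-1/2}$. For given $r$, after finitely many iterations the remainder is bounded by (i).
\end{proof}

\section{The limiting absorption principle and the wall waves}\label{S3}

For $k\ge K/2$ and real $c$, let $V^\pm(c)=b''/(v-c\mp i0)$ and $R_k^\pm(c)=(\partial_y^2-k^2-V^\pm(c))^{-1}$, with Dirichlet conditions. These operators solve the forward $(+)$ and backward $(-)$ evolution problems at phase speed $c$. We give $H^1_0$ the norm $\|\cdot\|_{1,k}$, and $H^{-1}$ the dual norm.

\begin{lemma}\label{lap}
{\rm(i)} As maps from $H^1_0$ to $H^{-1}$, we have $\|V^\pm(c)\|\lesssim1/k$ and $\|V^\pm(c)-V^\pm(c')\|\lesssim|c-c'|^{1/2}$. Hence $R_k^\pm(c):H^{-1}\to H^1_0$ has norm at most $2$, and is H\"older continuous in $c$ with exponent $1/2$.

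{\rm(ii)} Let $\chi\in C_c^\infty(-1,1)$ equal $1$ where $v$ is near $c$. The iterated commutators of $\chi\partial_v+\partial_c$ with $V^\pm$ and with $R_k^\pm$ are bounded between the same spaces. The bounds are polynomial in $k$, in the derivatives of $\chi$, and in the inverse distance from $c$ to $b({\rm supp}(1-\chi))$.

{\rm(iii)} The function $\Gamma_k=R_k^-(c_0)\delta_{y_0}$ satisfies
$$\Gamma_k(y_0)=-\frac{1+O(1/k)}{2k},\qquad\|e^{k|y-y_0|/2}\Gamma_k\|_{1,k}\lesssim k^{-1/2}.$$
\end{lemma}

\begin{proof}
The Fourier transform of $1/(v-c)$ is bounded uniformly for $c\notin\R$, and $\|\hat u\|_{L^1}\lesssim k^{-1/2}\|u\|_{1,k}$. This gives the first bound, also in the closed half planes. For the second, integrate by parts and use $\|\log(v-c)-\log(v-c')\|_{L^2}\lesssim|c-c'|^{1/2}$.

For (ii), the vector field is tangent to the walls and annihilates $v-c$ near $v=c$. Its commutator with $\partial_y^2-k^2-V$ is therefore a second order operator plus a smooth multiple of $1/(v-c\mp i0)$, and so maps $H^1_0$ to $H^{-1}$.

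The first part of (iii) follows from the Neumann series. For the second, conjugate by the weight. It commutes with $V$, and preserves the coercivity of $k^2-\partial_y^2$.
\end{proof}

A {\it term} of order $p$ and size $B$ is a function
$$e^{ikx-it(j_+v_++j_-v_-+\mu v)}a(t,y),\qquad\mu=k-j_+-j_-,\qquad|\partial_t^i\partial_y^na|\lap Bt^{p-i}.$$
The integers $k,j_\pm$ are $O(K)$, and each nonzero $j_\pm$ is at least $K/2$. The term is {\it free} if $j_+=j_-=0$. It is an {\it $\iota$-term} if only $j_\iota$ is nonzero, $\iota\in\{+,-\}$, and it is {\it resonant} if both are nonzero. Identities are needed only for $t\le T$, so we may multiply amplitudes by $\chi_0(t/T)$. We use three elementary rules.

(T1) The bracket of two terms of orders $p,p'$ is a term of order $p+p'+1$. It has order $p+p'$ if $k\mu'=k'\mu$.

(T2) The operator $\partial_t+b\partial_x$ acts on the amplitude of an $\iota$-term as $\partial_t+i\Phi$, where $\Phi=j_\iota(v-v_\iota)$. Where $|v-v_\iota|\gtrsim1/K$, it is inverted by $a\mapsto-\int_0^\infty e^{i\Phi t'}a(t+t')\,dt'$. After integration by parts this is $a/(i\Phi)$ plus an amplitude of one order less. Imposing zero data at $T_0$ adds a free term of order $0$. The primitive of a free term of order $-1$ is free of order $0$.

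(T3) If $\mu\ne0$, then $\Delta$ acts on amplitudes as $-(\mu b't)^2$ plus lower orders. By iteration and asymptotic summation, such a term is, up to order $-\infty$, the Laplacian of a term with the same phase and support and with order lower by two.

Let $\rho=c_1/K$, where $c_1>0$ is a small constant. The {\it bulk} is the set where $|v-v_\pm|\ge\rho$, and the {\it $\iota$-zone} is the set where $|v-v_\iota|\le2\rho$. We call a sum of $O(1)$ terms with $k=K+O(1)$ {\it admissible} if it consists of
\begin{itemize}
\item free terms of order $0$,
\item $\iota$-terms with $\mu=0$ of order $p_\iota$, and
\item $\iota$-terms with $\mu\ne0$ of order $p_\iota-1$, supported in $I_2$.
\end{itemize}
We consider the forward problem
\begin{equation}\label{ray}
(\partial_t+b\partial_x)W=\psi+P,\qquad\Delta\psi=b''\partial_xW+q,\qquad W(T_0)=0.
\end{equation}

\begin{lemma}\label{resp}
Let $q,P$ be sums of $O(1)$ free terms and $\iota$-terms of size $B$, with $k=K+O(1)$, supported in $I_2$. Suppose that the orders of $(q,P)$ are $(0,-2)$ for free terms, $(p_\iota+1,p_\iota-1)$ for $\iota$-terms with $\mu\ne0$, and $(p_\iota,p_\iota)$ for $\iota$-terms with $\mu=0$. Then the solution of \eqref{ray} has the following properties.

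{\rm(a)} In the bulk, $\psi$ and $W$ are admissible of size $B$.

{\rm(b)} In the $\iota$-zone, $(\psi,W)$ is the sum of three parts. The first has order $-\infty$. The second consists of $(-\iota)$-terms with $\mu=0$, order $p_{-\iota}$ and size $B$, which vanish at the wall. The third, $(\psi^\iota,W^\iota)$, is polynomially bounded in $H^1$ and has phase speeds within $8\rho$ of $v_\iota$. For a fixed $R$, and every $\zeta(y)$ supported in the zone and vanishing to order $m_\iota+1$ at the wall,
\begin{equation}\label{mom}
\Big|\int\psi^\iota\zeta\,dy\Big|+\Big|\int W^\iota\zeta\,dy\Big|\lap B\,t^{p_\iota}\|\zeta\|_{C^R}.
\end{equation}

{\rm(c)} Let $P=0$ and $q=g:=G(y)e^{iK(x-(t-T_0)v)}$, and put $G_\iota=\int Ge^{-K|y-\iota|}dy$. Then \eqref{mom} holds with $B=G_\iota$. Up to order $p_\iota-1$ and size $1$, the $\iota$-terms of $\psi$ and $W$, in the bulk and in the $(-\iota)$-zone, are
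$$\psi_\iota=a_\iota t^{p_\iota}e^{iK(x-v_\iota t)}\Phi_\iota(y),\qquad W_\iota=\frac{\psi_\iota}{iK(v-v_\iota)}.$$
Here $G_\iota\lap|a_\iota|\lap G_\iota$ and $|\partial_y^n\Phi_\iota|\lesssim K^ne^{-K|y-\iota|}$. At $y_0$ we have $|\Phi_\iota|\approx e^{-K|y_0-\iota|}$ and $\Phi_\iota'/\Phi_\iota=\iota K(1+o(1))$.
\end{lemma}

\begin{proof}
Let $\cC^n$ denote the $C^{n-1}$ functions of a real variable $d$ near $0$ with $|\partial_d^ja|\lap1+|d|^{n-j-\varsigma}$ for all $j$ and all $\varsigma>0$. This class is an algebra, closed under inversion of elements bounded from below, and $d\cdot\cC^{n-1}\subset\cC^n$. By dyadic decomposition, the Fourier transform exchanges localized elements of $\cC^n$ with amplitudes of order $-n-1$, on the range $t\lesssim T$. Put $n_\iota=m_\iota+2$.

{\bf Step 1: Reduction.} For each term with $\mu\ne0$ we solve \eqref{ray} locally, by a term with the same phase and support, applying (T3) and (T2) in turn. For free terms we integrate from $t=\infty$. Each cycle gains a factor $t^{-1}$ at least, so we can sum asymptotically. This produces admissible terms.

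What remains is \eqref{ray} with data at $T_0$ and with sources that have $\mu=0$ or order $-\infty$, all supported in $I_2$. For a fixed mode $k$, the transform $u(y,c)=\int_{T_0}^\infty e^{ikc(t-T_0)}\psi\,dt$ satisfies
\begin{equation}\label{res}
u=R_k^+(c)S,\qquad S=S_0+\frac{S_1}{v-c-i0}.
\end{equation}
The functions $S_0,S_1$ are smooth in $y$ and supported in $I_2$. They are smooth in $c$ away from $v_\pm$, belong to $\cC^{n_\iota}$ near $v_\iota$, and are symbols as $|c|\to\infty$. In case (c) we have directly $S_0=0$ and $S_1=G/(iK)$. We normalize $B=1$.

{\bf Step 2: Speeds with $|c-v_\pm|\ge\rho/4$.} Choose $\chi=1$ at distance at least $\rho/8$ from the walls. By Lemma \ref{lap}(ii), $(\chi\partial_v+\partial_c)^ju$ is $\lap1$ in $H^1$ for every $j$. The differential equation for $u$ then gives, by induction,
$$|\partial_v^i(\chi\partial_v+\partial_c)^ju|\lap1+|v-c|^{1-i-\varsigma}.$$
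So $u$ is smooth for $v\ne c$, and of class $\cC^1$ in $d=v-c$. Its contribution to $\psi$ is a free term of order $-2$. For large $|c|$, $u$ is a symbol in $c$, and its contribution has order $-\infty$ for $t\ge T_0+1$. For $t\le T_0+1$, all derivatives of the solution are $\lap1$ by \eqref{ray}.

{\bf Step 3: Speeds with $|c-v_+|\le8\rho$.} Speeds near $v_-$ are treated in the same way. Let $d=v_+-c$, and let $y_1$ be the point where $v=v_+-16\rho$. For $y\ge y_1$ the homogeneous equation has the Frobenius solutions
$$\varphi_1=(v-c)U_1(v,c),\qquad\varphi_2=U_2(v,c)+\varpi(c)\varphi_1\log(v-c-i0),$$
where $\varpi=b''/(b')^2$, regarded as a function of $v$, vanishes to order $m_+$ at $v_+$. Rescaling by $k$ shows that $U_1,U_2$ are analytic and equal $1+O(c_1)$, and that each derivative costs a factor $k$. The solution vanishing at the wall is $\varphi=\varphi_1-\tilde d\varphi_2$, where
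\begin{equation}\label{dt}
\tilde d=\frac{\varphi_1}{\varphi_2}\Big|_{v=v_+}=(\text{smooth})-\varpi_0\,d^{\,n_+}\log(d-i0)+\cC^{n_++1},\qquad\varpi_0\ne0.
\end{equation}
Also $\tilde d\in d\cdot\cC^{n_+-1}$.

On $[-1,y_1]$ the potential $V$ is analytic in $c$, with $|V|\lesssim K$ and $\int|V|\,dy\lesssim\log K$. Let $\Phi$ be the homogeneous solution there with $\Phi(-1)=0$ and $\Phi(y_1)=1$. By Volterra iteration, $\Phi$ and $\Phi'/k$ differ from their values for $V=0$ by $O(K^{-1}\log K\,e^{-k(y_1-y)})$. This holds also for complex $c$ within $9\rho$ of $v_+$.

Let $u^D$ solve the equation in \eqref{res} on $[-1,y_1]$ with Dirichlet conditions. Then $u=u^D+u(y_1)\Phi$ for $y\le y_1$, and $u=u(y_1)\varphi/\varphi(y_1)$ for $y\ge y_1$. Matching the derivatives gives
\begin{equation}\label{match}
u(y_1,c)=-\frac{\int\Phi S\,dy}{(\Phi'-\varphi'/\varphi)(y_1)}.
\end{equation}
The denominator is comparable to $1/\rho$, since $\varphi'/\varphi\approx-1/\rho$ dominates when $c_1$ is small. Therefore $u$ is smooth in $y$ with values in $\cC^{n_+}$, away from $v=c$. Near the wall, $u=a(c)\varphi$ with $a\in\cC^{n_+}$.

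{\bf Step 4: Proof of (a) and (b).} For (a), we split $u$ using cutoffs supported in $|c-v_\iota|\le\rho/2$. Steps 2 and 3 give the form of $\psi$, and (T2) gives that of $W$.

For (b), we use cutoffs that equal $1$ for $|c-v_\iota|\le4\rho$ and vanish beyond $8\rho$. In the zone the transform of $W$ is $u/(ik(v-c-i0))$, so only \eqref{mom} needs proof. For $\iota=+$,
$$\int\frac{\zeta u}{v-c-i0}\,dy=a(c)\int\zeta\Big[U_1-\frac{\tilde d\,U_2}{v-c-i0}-\tilde d\,\varpi(c)U_1\log(v-c-i0)\Big]dy.$$
Since $\zeta$ vanishes to order $m_++1$, the integral of $\zeta U_2/(v-c-i0)$ is a smooth function plus a smooth multiple of $d^{\,m_++1}\log(d-i0)$. The integral with the logarithm is one order smoother. By \eqref{dt} the whole expression lies in $\cC^{n_+}$, and so does $\int\zeta u\,dy$. This proves \eqref{mom}.

{\bf Step 5: Proof of (c).} The numerator in \eqref{match} is now analytic in $c$ and $O(G_+/K)$. At $c=v_+$ it is comparable to $G_+/K$, because $\Phi>0$ and $v<v_+$ on ${\rm supp}\,G$. This gives \eqref{mom} with $B=G_+$. The denominator is a smooth function of $(c,\tilde d)$. Its derivative in $\tilde d$ at $(v_+,0)$ is $(\varphi_2'\varphi_1-\varphi_1'\varphi_2)/\varphi_1^2$, which has size $\rho^{-2}$. By \eqref{dt}, modulo smooth functions and $\cC^{n_++1}$, the function $u$ is a nonzero multiple of $d^{\,n_+}\log(d-i0)\,\Phi(y,v_+)$. The coefficient is comparable to $G_+$ up to powers of $K$. We take $\Phi_+=\Phi(\cdot,v_+)$, continued as a solution to the whole bulk, and invert the transform.
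\end{proof}

\begin{lemma}\label{first}
Let $\cL f_1=0$ and $f_1(T_0)=Ge^{iKx}$. There is a pair $(\psi,W)$ such that, up to negligible errors,
$$f_1=g-\{W,\Omega\},\qquad\Delta^{-1}f_1=\psi,\qquad\bar DW=\psi.$$
It is the sum of the pair in Lemma \ref{resp}{\rm(c)} and a pair satisfying {\rm(a)} and {\rm(b)} with size $\epsilon$.
\end{lemma}

\begin{proof}
We solve \eqref{ray} with $q=g-\{W,\bar\omega\}$ and $P=-\{\bar\psi,W\}$ by iteration. Suppose that $W$ is admissible of size $B$. By (T1), $\{W,\bar\omega\}$ and $\{\bar\psi,W\}$ satisfy the hypotheses of Lemma \ref{resp} with size $\epsilon B$. The only case to check is an $\iota$-term of $\{W,\bar\omega\}$ with $\mu=0$. It comes either from a term of $W$ with $\mu\ne0$, which has order $p_\iota-1$, or from the zero mode of $\bar\omega$, in which case there is no loss in (T1).

After $N$ iterations the error is negligible. The supports of $g$ and $\bar\psi$ are disjoint, so $\bar Dg=0$. Since $\bar D$ is a derivation of the bracket and $\bar D\Omega$ is negligible, $\cL(g-\{W,\Omega\})$ is negligible. Now apply Lemma \ref{tame}(i).
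\end{proof}

\section{The echo chain for the adjoint equation}\label{S4}

Let $\eta_0=KT/2$ and $t_1=T^{9/10}$. Fix a Schwartz function $a\ge0$, $a\not\equiv0$, with compactly supported Fourier transform, and put
$$\fa(\eta)=a\big((\eta-\eta_0)/\sqrt T\big),\qquad q_0=\fa(Kt)\,e^{iK(x-c_0t)}\beta(y).$$
Fix $\chi_1\in C_c^\infty(-1,1)$ with $\chi_1=1$ on $I_6$, and let
$$Z=T^{-1/2}(\chi_1\partial_v+t\partial_x-i\eta_0).$$
For the $k$th mode, $\cX$ denotes $L^2_t(\R;H^1_0)$ and $\cX^*=L^2_t(\R;H^{-1})$.

\begin{lemma}\label{adj}
There are functions $h,\psi^*$, vanishing at the walls and with modes $K/2\le k\lesssim\log T$, and numbers $B_k\lap T^{C_A}$, with the following properties.

{\rm(i)} On $[2t_1,T]$ we have $\bar Dh=\psi^*$ and $\Delta\psi^*=\{\Omega,h\}+q_0$, up to negligible errors. Both functions are negligible for $t\ge3T/4$.

{\rm(ii)} Their phase speeds lie in $[c_0-2w,c_0+2w]$.

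{\rm(iii)} For all $i,j$, we have $\|Z^j\psi_k^*\|_\cX+\sup_t\|Z^jh_k\|_{L^2(I_6)}\lap B_k$. Outside $I_3$,
$$\Big\|\partial_y^i\Big(\frac{kt-\eta_0}{\sqrt T}\Big)^j(\psi^*_k,h_k)\Big\|_{L^2_{t,y}}\lap B_k.$$

{\rm(iv)} Put $B=B_{2K}$. Then $B_k\lap B$ for $k=2K+O(1)$, and for some $\alpha_*\in\mathbb C$,
$$\big\|\psi^*_{2K}-\alpha_*\fa(2Kt)e^{-2iKc_0t}\Gamma_{2K}\big\|_\cX\lap T^{-1/4}B,$$
$$e^{-CK}B\lap|\alpha_*|T^{1/4},\qquad(c\,\epsilon T/K)^{K/\ell}\lap|\alpha_*|.$$
\end{lemma}

\begin{proof}
{\bf Step 1: The equation.} Let $\theta(t)$ equal $1$ on $[2t_1,T]$ and be supported in $[t_1,2T]$, with $|\theta^{(j)}|\lesssim t^{-j}$. Multiply the amplitudes of $\bar\psi$ and $\bar\omega$ by $\theta$, and then remove time frequencies above $T^{-1/2}$ by a smooth multiplier. The second operation causes only negligible, rapidly decaying changes. Call the results $\tilde\psi,\tilde\omega$, and define $\tilde\theta$ from $\theta$ in the same way.

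Let $\cI\Xi$ solve $(\partial_t+b\partial_x)\cI\Xi=\Xi$ and vanish at $t=+\infty$. Let $R=R^-$ and $V=V^-$ act on each phase speed. We shall take $h=\cI\Xi$ and $\psi^*=\Xi+\{\tilde\psi,h\}$, where, up to a negligible error,
\begin{equation}\label{Xi}
\Xi=Rq_0-R\{\cI\Xi,\tilde\omega\}-(1+RV)\{\tilde\psi,\cI\Xi\}=:Rq_0+\cK\Xi+\cK'\Xi.
\end{equation}
Here $\cK\Xi=-R\{\cI\Xi,\epsilon\tilde\theta\beta e^{i\ell(x-tv)}\}$ raises the mode by $\ell$, and $\cK'$ contains everything else. Equation \eqref{Xi} implies the two equations in (i).

{\bf Step 2: Bounds for $\cK$ and $\cK'$.} Let $\Xi$ have mode $k$, let $l=\pm\ell$ and $k'=k+l$, and let $\gamma(y)$ be smooth. Take Fourier transforms in $v$, and set
$$m(\eta)^2=\int\big(k^2+(\eta-kt')^2\big)\,|\widehat{\gamma\Xi}(t',\eta-kt')|^2dt'.$$
Then $\|m\|_{L^2}\lesssim\|\Xi\|_\cX$. The Cauchy--Schwarz inequality in $t'$ gives $\sup_t\|\cI\Xi\|_{L^2}\lesssim\|\Xi\|_\cX$, and also
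\begin{equation}\label{schur}
\big\|\tilde\theta e^{il(x-tv)}\D(\gamma\,\cI\Xi)\big\|_{\cX^*}^2\lesssim\int\frac{m(\eta)^2\eta^2}{k^2k'^2}\iint_{t<t'}\frac{\tilde\theta(t)^2\,dt\,dt'}{\langle t-\eta/k'\rangle^2\langle t'-\eta/k\rangle^2}\,d\eta.
\end{equation}
Since $|\eta|/k'\le|t|+\langle t-\eta/k'\rangle$, the right side is $O((T/k)^2\|\Xi\|_\cX^2)$. If $l=-\ell$, then $kt'-k't\ge\ell t$ for $t'\ge t\ge0$. One of the two brackets is then $\gtrsim t/k$, and the right side is $\lap T\|\Xi\|_\cX^2$. The parts of the Poisson bracket in which $\D$ does not fall on $\cI\Xi$ are smaller.

Let $|\Xi|_r=\sum_{j\le r}\|Z^j\Xi\|_\cX$, and suppose that the phase speeds are as in (ii). On $I_6$ the operator $Z$ commutes with $\cI$, and with $e^{il(x-tv)}$. Its commutators with the amplitudes, and with $R$ and $V$, carry a factor $T^{-1/2}$. For $R$ and $V$ this is Lemma \ref{lap}(ii), since $t\partial_x$ corresponds to $\partial_c$. Hence, for large $T$,
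\begin{equation}\label{KK}
|\cK\Xi|_r\le\frac{C_1\epsilon T}{k}\,|\Xi|_r,\qquad|\cK'\Xi|_r\lap T^{-1/4}|\Xi|_{r+2},
\end{equation}
where $C_1$ depends only on $b,\beta,\ell$. For the second bound, the part with $l=-\ell$ gains $\epsilon T^{1/2}$ by \eqref{schur}. In the other parts, each derivative of $\cI\Xi$ costs $\lap T$ on $I_1$. So $\tilde\omega-\epsilon\tilde\theta F$ contributes $\epsilon Tt_1^{-1/2}$ in $L^2_{t,y}$, and $\tilde\psi$ contributes $\epsilon T^2t_1^{-3/2}$ in $\cX$.

{\bf Step 3: Proof of (i)--(iii).} Let $\Xi$ be the sum of all words in $\cK$ and $\cK'$, applied to $Rq_0$, that have at most $N$ letters $\cK'$ and at most $C_2\log T$ letters $\cK$. There are $\lap1$ such words. Set $B_k=T^{1/4}$ for $k\le K$, and $B_{k+\ell}=(C_1\epsilon T/k)B_k$ for $k\ge K$. By \eqref{KK}, a word with $i$ letters $\cK'$ contributes $\lap T^{-i/4}B_k$ to the mode $k$. Moreover
$$B_{K+n\ell}\le T^{1/4}(C_1\epsilon T/\ell)^n/n!\,.$$
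Thus $B_k\le T^{C_A}$, and the error in \eqref{Xi} is negligible if $C_2$ is large, depending on $N$.

A letter $\cK$ shifts the time frequency by $\ell v+O(T^{-1/2})$, with $|v-c_0|\le w$. A letter $\cK'$ shifts it by $O(1)$. At mode $k$ the time frequency therefore stays within $2kw$ of $kc_0$. This proves (ii) and justifies the use of \eqref{KK}.

The value of each letter at time $t$ depends only on later times, and $q_0$ is negligible for $t\ge3T/4$. This gives the last claim of (i). The derivatives lost by $\cK'$ are recovered here by interpolation.

The first part of (iii) follows from \eqref{KK}. Outside $I_3$, the time transform of $\psi^*_k$ solves a regular homogeneous equation in $y$, and that of $h_k$ is obtained by dividing by $ik(v-c)$. Each $y$ derivative thus costs $\lap1$ there, which gives the second part.

{\bf Step 4: Proof of (iv).} Up to an error $\lap T^{-1/4}B$, the mode $\psi^*_{2K}$ equals $\cK^{K/\ell}Rq_0$. We compute one step of this chain, for $K\le k\le2K$ and $k'=k+\ell$. Let $\Xi=\fa(kt)e^{ik(x-c_0t)}\Gamma(y)$ with $\|\Gamma\|_{1,k}\lap1$, so that $\|\Xi\|_\cX\lap T^{1/4}$. We claim that
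\begin{equation}\label{step}
\Big\|\cK\Xi-\frac{2\pi\epsilon\ell\eta_0\Gamma(y_0)}{k}\,\fa(k't)e^{ik'(x-c_0t)}\Gamma_{k'}\Big\|_\cX\lap1.
\end{equation}
Let $t_m$ be the midpoint of $\eta_0/k'$ and $\eta_0/k$. For $t\ge t_m$ and $|kt'-\eta_0|\le T^{3/4}$ we have $|k't-kt'|\gtrsim T$. So one of the brackets in \eqref{schur} is $\gtrsim T/K$, and these times contribute $\lap T^{-1/4}$. For $t\le t_m$, up to a negligible error,
$$\cI\Xi=-k^{-1}e^{ik(x-tv)}\,\Gamma(y)\,\check\fa(v-c_0),\qquad\check\fa(z)=\int\fa(\eta)e^{i\eta z}d\eta.$$
The function $\check\fa$ is supported in $|z|\lesssim T^{-1/2}$, has $L^2$ norm $O(T^{1/4})$, and oscillates with frequency $\eta_0+O(\sqrt T)$. Also $\Gamma\in C^{1/2}$, and $\|e^{ik'(x-tv)}\gamma\|_{\cX^*}\lesssim\|\gamma\|_{L^2}$ for $\gamma=\gamma(y)$. Hence, with an error $\lap1$ in $\cX^*$,
$$-\{\cI\Xi,\epsilon\tilde\theta\beta e^{i\ell(x-tv)}\}=\frac{\epsilon\ell\eta_0}{k}\,b'(y_0)\Gamma(y_0)\,e^{ik'(x-tv)}\,\check\fa(v-c_0).$$
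The Fourier transform in $v$ of $e^{-ik'tv}\check\fa(v-c_0)$ is $2\pi e^{-i(\xi+k't)c_0}\fa(k't+\xi)$, and
$$\iint\frac{|\fa(k't+\xi)-\fa(k't)|^2}{k'^2+\xi^2}\,d\xi\,dt\lesssim1.$$
So we may replace $b'(y_0)e^{-ik'tv}\check\fa(v-c_0)$ by $2\pi\fa(k't)e^{-ik'c_0t}\delta_{y_0}$. The phase speeds of this function are within $O(T^{-1/2})$ of $c_0$. By Lemma \ref{lap}(i) we may then replace $R$ by $R^-_{k'}(c_0)$, which proves \eqref{step}.

In the same way, $Rq_0=\fa(Kt)e^{iK(x-c_0t)}R_K^-(c_0)\beta$ with an error $\lap1$, and the Neumann series gives $|R^-_K(c_0)\beta(y_0)|\approx K^{-2}$. By Lemma \ref{lap}(iii), each later step multiplies the coefficient by a factor comparable to $\epsilon T/K$. We take $C_1$ so large that $C_1\epsilon T/k$ exceeds this factor. By \eqref{KK}, the errors of the $K/\ell$ steps add up to $\lap T^{-1/4}B$. This proves (iv).
\end{proof}

\section{Growth of the second variation}\label{S5}

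\begin{proposition}\label{grow}
Let $f_1$ be as in Lemma \ref{first}, and let $\cL f_2=-\{\Delta^{-1}f_1,f_1\}$, $f_2(T_0)=0$. If $\kappa$ is small, then for every $n$ there is $A$ such that $\cN_0(f_2)\ge T^{n}$ for large $N$ and $T$.
\end{proposition}

\begin{proof}
Let $\pair{f,f'}=\int_{T_0}^T\!\int f\,\overline{f'}\,dxdy\,dt$, and let $\equiv$ denote equality up to negligible errors.

{\bf Step 1: Duality and a normal form.} Let $\vartheta(t)$ vanish for $t\le2t_1$ and equal $1$ for $t\ge4t_1$. Suppose that the norms $\|f\|_r$ are bounded by a power of $T$ independent of $r$. Then $\pair{\vartheta'f,h}\equiv0$. Indeed, in $I_6$ the operator $\D$ costs $\lap t_1$ on $\vartheta'f$, whereas it equals $i\eta_0+O(\sqrt T)$ on $h$. Outside $I_3$, the function $h$ is negligible at these times. This applies to $f_2$, by Lemma \ref{tame}(ii). So Lemmas \ref{first} and \ref{adj}(i) give
\begin{equation}\label{dual}
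\pair{\Delta^{-1}f_2,q_0}\equiv-\pair{\vartheta S,h},\qquad S=-\{\psi,g-\{W,\Omega\}\}.
\end{equation}
Put $Q=\frac12\{W,\{W,\Omega\}\}-\{W,g\}$. By the Jacobi identity,
$$S\equiv\bar DQ+\tfrac12\{\{\psi,W\},\Omega\}.$$
Let $\chi_2(y)$ vanish where $|v-v_\pm|\le\rho$ and equal $1$ outside the two zones. Both $\bar D$ and $\{\Omega,\cdot\}$ commute with $\chi_2$. All modes of $S$, $Q$ and $\{\psi,W\}$ are $2K+O(1)$, so they do not pair with $q_0$. Integrating by parts,
\begin{equation}\label{three}
\pair{\vartheta S,h}\equiv\tfrac12\pair{\vartheta\chi_2\{\psi,W\},\Delta\psi^*}-\pair{\vartheta\chi_2Q,\psi^*}+\pair{\vartheta S,(1-\chi_2)h}.
\end{equation}
In the bulk, $Q$ and $\{\psi,W\}$ are sums of terms.

{\bf Step 2: Nonresonant terms.} These are negligible. To see this, move $\Delta$ onto the term, and split it into a part supported in $I_5$ and a part supported outside $I_4$.

Outside $I_4$, a term with $\mu\ne0$ is negligible by integration by parts in $y$, using Lemma \ref{adj}(iii). In $I_5$, a free term is negligible by integration by parts in $Z$, since $\D$ costs $\lap1$ on it.

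There remain $\iota$-terms, which are supported in $I_5$ or have $\mu=0$. For them $j_\iota\ge K-O(1)$ and $|\mu|\le K+O(1)$. The time frequency differs from $kc_0$ by
$$|j_\iota(v_\iota-c_0)+\mu(v-c_0)|\ge15Kw-O(1)>3kw.$$
The amplitudes vary on the time scale $t_1$, so these terms are negligible by Lemma \ref{adj}(ii).

{\bf Step 3: Resonant terms.} A resonant term has $\mu=0$ or is supported in $I_2$. So $Z$ acts on it as $iT^{-1/2}((j_++j_-)t-\eta_0)$ plus a small error. By Lemma \ref{adj}(iii), for any $\varsigma>0$, only a window of length $T^{1/2+\varsigma}$, at times $t\approx T/4$, contributes.

The leading parts $\psi_\pm,W_\pm$ of Lemma \ref{resp}(c) contribute to $\chi_2\{\psi,W\}$ and to $-\frac12\chi_2\{W,\{W,b'\}\}$ the expressions
$$a_+a_-t^{-M}e^{2iK(x-c_0t)}X(y),\qquad a_+a_-t^{-M}e^{2iK(x-c_0t)}X_1(y).$$
We show that all other resonant terms contribute $\lap T^{-M}B$. By (T1), at times $t\approx T$, those of $\{\psi,W\}$ and $\{W,\{W,b'\}\}$ are $\lap T^{-M-1}$. The terms of $\{W,\{W,\bar\omega\}\}$ have size $\epsilon$ and order $2-M$. If $\mu\ne0$, such a term is by (T3) the Laplacian of a term that is $\lap T^{-M-1}$. If $\mu=0$, there are two cases. Either both factors $W$ have $\mu=0$, and (T1) has no loss. Or one factor has $\mu\ne0$, and so has size $\epsilon$ and one order less. In both cases the term is $\lap T^{-M-1}$. The bracket $\{W,g\}$ has no resonant terms. By Lemma \ref{adj}(iii),
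$$\sup_t\|\{\Omega,h\}_k\|_{L^2}+\|\psi_k^*\|_\cX\lap B\qquad\text{for }k=2K+O(1),$$
and the window has length at most $T$. This proves the claim.

In the leading parts we replace $\psi^*_{2K}$ by its main term from Lemma \ref{adj}(iv), again with an error $\lap T^{-M}B$. Since $(\partial_y^2-4K^2)\Gamma_{2K}=\delta_{y_0}+V\Gamma_{2K}$, the integral in $y$ becomes
\begin{equation}\label{yint}
\tfrac12X(y_0)+\tfrac12\int X\,\overline{V\Gamma_{2K}}\,dy-\int X_1\overline{\Gamma_{2K}}\,dy.
\end{equation}
Lemma \ref{resp}(c) shows that, at $y_0$,
$$\{\psi_-,W_+\}=\frac{2K\psi_+\psi_-}{c_0-v_+}(1+o(1)),\qquad\{\psi_+,W_-\}=-\frac{2K\psi_+\psi_-}{c_0-v_-}(1+o(1)).$$
Since $c_0-v_+=-(c_0-v_-)$, the two expressions have the same sign, and $|X(y_0)|\approx Ke^{-2K}$. Furthermore $|X|+K^{-1}|X'|+|X_1|$ is $O(Ke^{-2K})$ on $I_6$, and $O(K^Ce^{-2K})$ everywhere. By Lemma \ref{lap}(i) and (iii), applied with the weight $e^{K|y-y_0|}$, the two integrals in \eqref{yint} are $O(e^{-2K})$. So \eqref{yint} has modulus comparable to $Ke^{-2K}$. Finally, $\int t^{-M}\fa(2Kt)\,dt\approx K^{-1}T^{1/2-M}$ over the window. The leading parts therefore contribute a number of modulus comparable to
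$$\mathfrak M=|\alpha_*|\,|a_+a_-|\,e^{-2K}\,T^{1/2-M}.$$

{\bf Step 4: The zones.} In the $\iota$-zone, $S=-\{\psi,b''\partial_xW\}$. Put $Y=(1-\chi_2)h$. By Lemma \ref{adj}(iii), $Y$ is smooth in $y$ and concentrated on the time window. We insert the decomposition of Lemma \ref{resp}(b). The parts of order $-\infty$ are negligible. So are products of two parts attached to the same wall, by their phase speeds. Denote the second part by $(\psi^{-\iota},W^{-\iota})$. After integration by parts, the two mixed products are, up to sign,
$$\int\partial_xW^\iota\;b''\{\psi^{-\iota},\overline Y\}\,dxdy,\qquad\int\psi^\iota\,\{b''\partial_xW^{-\iota},\overline Y\}\,dxdy.$$
The functions $Y$, $\psi^{-\iota}$ and $W^{-\iota}$ vanish at the wall. So both test functions vanish there to order $m_\iota+1$, and \eqref{mom} applies at each time.

By Lemma \ref{resp}(c), $(\psi^{-\iota},W^{-\iota})$ and its derivatives are $\lap(G_{-\iota}e^{-2K}+T^{-1})T^{p_{-\iota}}$ in the zone. By Lemma \ref{adj}(iv), Lemma \ref{lap}(iii) and the homogeneous equation outside $I_3$,
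$$\int\|Y_{2K}\|_{C^{R+1}}\,dt\lap e^{-cK}|\alpha_*|T^{1/2}+B.$$
The other modes $k=2K+O(1)$ satisfy $\int\|Y_k\|_{C^{R+1}}dt\lap T^{1/4}B$, and they pair only with parts of size $\epsilon$. Hence the zones contribute $\lap e^{-cK}\mathfrak M+T^{-M}B$.

{\bf Step 5: Conclusion.} Since $G_\pm\gtrsim e^{-2K}$, Lemma \ref{adj}(iv) gives $e^{-CK}T^{1/4-M}B\lap\mathfrak M$. We fix $\kappa$ so small that $e^{CK}\le T^{1/8}$. This choice does not depend on $A$. All errors are now $o(\mathfrak M)$, as $e^{-cK}$ is a negative power of $T$. By \eqref{dual},
$$e^{-CK}T^{-M}(c\,\epsilon T/K)^{K/\ell}\lap\mathfrak M\lesssim|\pair{\Delta^{-1}f_2,q_0}|\lesssim T\,\cN_0(f_2).$$
Finally, $(c\,\epsilon T/K)^{K/\ell}=T^{\kappa\log(cA/(\ell\kappa))+o(1)}$, and this exponent tends to infinity with $A$.
\end{proof}

\section{Proof of the main theorem}\label{S6}

Let $\gamma=\alpha/4$ and $Y=T^{-3/2-\gamma}$. For given data $G_*$, define the Taylor coefficients
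$$\cL f_1=0,\quad f_1(T_0)=G_*;\qquad\cL f_j=-\sum_{i+i'=j}\{\Delta^{-1}f_i,f_{i'}\},\quad f_j(T_0)=0\quad(2\le j\le J).$$
The coefficient $f_2$ is a quadratic form in $G_*$. By Proposition \ref{grow} and polarization, we can fix $A$ and a real $G_*$, equal to one of $G\cos Kx$, $G\sin Kx$ or their sum, such that $\cN_0(f_2)\ge T^{2C_*+4}$.

{\bf Step 1: Choice of the amplitude.} Let $\delta$ be the largest number such that $g_j=\delta^jf_j$ satisfies $\cN_0(g_j)\le Y$ for all $j\le J$. Then $\delta\le T^{-C_*-2}$. By Lemma \ref{tame}(ii) and \eqref{bil}, $f_j\prec T^{C_{A,j}}$. Interpolation therefore gives $g_j\prec Y$. We claim that
\begin{equation}\label{log}
\Theta g_j\prec\delta\,T^{-\gamma\lfloor\log_2j\rfloor}.
\end{equation}
For $j=1$ this is Lemma \ref{tame}(ii). For $j\ge2$, in each bracket we put the weight $\Theta$ on the factor with the larger index, which is at least $j/2$. By \eqref{bil}, the other factor gains $T^{3/2}Y=T^{-\gamma}$. So \eqref{log} follows by induction.

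{\bf Step 2: The exact solution.} For $z\in[0,1]$, let $\omega_*=\bar\omega+\sum_{j\le J}z^jg_j$, and let $\omega$ solve \eqref{Eu} with $\omega(T_0)=\omega_*(T_0)$. The error of $\omega_*$ consists of the error of $\bar\omega$ and of brackets with $i+i'>J$. By \eqref{log}, its norm in $L^1_t\|\cdot\|_3$ is
$$e\lap T\epsilon^N+T^{C_A-\gamma\lfloor\log_2J\rfloor}.$$
Let $\varrho=\sup_{[T_0,t]}\|\omega-\omega_*\|_3$. The quadratic term in the equation for $\omega-\omega_*$ is a transport term, and it contributes $O(T^C\varrho^2)$ to the energy estimates of order at most three. The proof of Lemma \ref{tame}(i) therefore gives $\varrho\lesssim T^{C_A}(e+\varrho^2)$, where $C_A$ does not depend on $J$ or $N$. We fix $J$ and then $N$ large. By continuity, $\varrho\le T^{-10}$ on $[T_0,T]$.

{\bf Step 3: The vertical velocity.} For some $j\le J$ we have $\cN_0(g_j)=Y$. Write $f=g_j$, $\psi=\Delta^{-1}f$ and $U=\|\partial_x\psi\|_{L^2_{t,x,y}}$. We claim that
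\begin{equation}\label{U}
Y\lap U.
\end{equation}
By \eqref{bil} and \eqref{pert}, $\cL_0f=S$ with $\|f(T_0)\|_0+\int\|S\|_0\,dt\lap T^{-\gamma}Y$. Let $f_k^\sharp(\eta)=\sup_t|\hat f_k(t,\eta-kt)|$. Integrating $(k^2+(\eta-kt)^2)^{-1}$ in time shows that $\cN_0(f)\lesssim\|f^\sharp\|_{\ell^2L^2}$.

We bound $f^\sharp$ by integrating the equation along $\xi=\eta-kt$. The term $b''\partial_x\psi$ and the first part of \eqref{react} are smooth multiples of $k\psi_k$, with coefficients $\lap1$. For these we use the Cauchy--Schwarz inequality in time with the weight $\langle\eta-kt\rangle^{3/2}$. They contribute
$$\lap\|\partial_x\psi\|_{L^2_{t,x}H_y^{3/4}}\lesssim U^{1/4}\,\|\fD_1(f)\|_{L^2_t}^{3/4}\lap U^{1/4}Y^{3/4}.$$
The second part of \eqref{react} contributes $O(\epsilon\int\|\nabla\psi\|_{L^2}dt)$. For the nonzero modes this is $O(\epsilon T^{1/2}Y)$. The average in $x$ satisfies $\partial_t\langle f\rangle=\langle S\rangle-\epsilon\,\partial_y\langle F\partial_x\psi\rangle$, so
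$$\sup_t\|\partial_y\langle\psi\rangle\|_{L^2}\lap T^{-\gamma}Y+\epsilon T^{1/2}U.$$
Altogether, $Y\lap U^{1/4}Y^{3/4}+U+T^{-\gamma}Y$, which proves \eqref{U}.

{\bf Step 4: Conclusion.} All norms on polynomials of degree $J$ are equivalent, so by \eqref{U} there is $z\in[0,1]$ with
$$Y\lap\Big\|\sum_jz^j\partial_x\Delta^{-1}g_j\Big\|_{L^2([T_0,T];L^2)}.$$
For $t\le1/\epsilon$ we have $\Theta^{-1}\lesssim T^{C_*}$. By \eqref{log}, these times contribute $\lap T^{-2}\ll Y$. The norm of $\partial_x\bar\psi$ in $L^2([1/\epsilon,T];L^2)$ is $O(\epsilon^{5/2})\ll Y$. Together with Step 2, this gives a time $t\in[1/\epsilon,T]$ at which the exact solution satisfies
$$T^{-2-\gamma}\lap\|u^y(t)\|_{L^2}.$$
The data $\omega_0=\bar\omega(T_0)+z\delta G_*$ are real, have mean zero, and are supported in $\T\times I_2$. Since $K^s=o(\log T)$, we have $\|G_*\|_{\mathcal G^{\lambda,s}}\lap1$, and so $\|\omega_0\|_{\mathcal G^{\lambda,s}}\lap\epsilon$.

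Given $\epsilon_*$, choose $T$ so that $\epsilon=\epsilon_*^{1+\alpha/4}$, and translate time by $T_0$. For small $\epsilon_*$ we obtain $\|\omega_0\|_{\mathcal G^{\lambda,s}}\le\epsilon_*$, and $t_*=t-T_0$ lies in $[\epsilon_*^{-1},\epsilon_*^{-1-\alpha}]$. Moreover $t_*^2\|u^y(t_*)\|_{L^2}\ge T^{-\alpha/4-o(1)}\ge\epsilon_*^\alpha$. This proves Theorem \ref{thm}. \qed

\appendix
\section{Proof of Lemma \ref{bg}}

In the variables $z=x-tv$ and $v$, we have $\Delta=t^2(b')^2\partial_z^2+tD_1+D_2$, where $D_j$ has order $j$ in $\partial_v$ and analytic coefficients. Consider formal series $\sum_jt^{-j}\phi_j(z,v)$ with finitely many modes in $z$, supported in ${\rm supp}\,\beta$, and satisfying
\begin{equation}\label{gev}
|\partial_v^n\phi_j|\le C^{n+j+1}\big((n+j)!\big)^\sigma.
\end{equation}
This class is closed under products, under multiplication by $t$ and by analytic functions, under differentiation, and under termwise integration from $t=\infty$.

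We construct a formal solution $\psi=\sum_{i\ge1}\epsilon^i\psi^{(i)}$ of \eqref{Eu}, in which each $\psi^{(i)}$ belongs to this class and starts at $t^{-2}$. Suppose that the lower orders in $\epsilon$ are known.

The average of \eqref{Eu} in $x$ is the second $y$ derivative of the equation $\partial_t\langle\psi\rangle=-\langle\partial_x\psi\,\partial_y\psi\rangle$. At order $\epsilon^i$ its right side is known and starts at $t^{-3}$. This determines $\langle\psi^{(i)}\rangle$.

For a mode $l\ne0$, let $\phi_j$ and $\omega_j$ be the coefficients of $\psi^{(i)}$ and $\Delta\psi^{(i)}$. The equations are
$$\omega_j=-l^2(b')^2\phi_{j+2}+D_1\phi_{j+1}+D_2\phi_j,\qquad-j\omega_j=il\,b''\phi_{j+1}+S_j\quad(j\ge1),$$
where the $S_j$ come from the known nonlinear terms, which start at $t^{-2}$. We take $\omega_0=\beta$ if $i=1$ and $l=\pm\ell$, and $\omega_0=0$ otherwise. This determines all the $\phi_j$. Let $|\phi|_j=\sup_nR^{-n}((n+j)!)^{-\sigma}\|\partial_v^n\phi\|_\infty$, with $R$ large. Multiplication by an analytic function is bounded in these norms uniformly in $j$, and $|\partial_v\phi|_{j+1}\le R|\phi|_j$. Hence
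$$|\phi_{j+2}|_{j+2}\le C\big(|\phi_{j+1}|_{j+1}+|\phi_j|_j\big)+C^{j+1},$$
which gives \eqref{gev}.

Define $\bar\psi$ by keeping the terms with $i\le N$ and $j\le n_0=\lfloor c_2T_0^{1/\sigma}\rfloor$. Here $c_2$ is so small that $C^j(j!)^\sigma T_0^{-j}\le e^{-j}$ for $j\le3n_0$. The bounds on the amplitudes follow from \eqref{gev}. The error in \eqref{Eu} consists of terms of order $\epsilon^{N+1}$ or higher, and of terms with powers $t^{-j}$, $n_0-2\le j\le3n_0$. The latter are $O(e^{-n_0/2})$, and this is smaller than any power of $T$ because $\sigma'>\sigma$.

Finally, $\bar\omega(T_0)$ has $O(1)$ modes $e^{il(x-T_0b(y))}a(y)$, with $|\partial_y^na|\le\epsilon\,C^{n+1}(n!)^\sigma$. Since $b$ is analytic, the Fourier transform of such a mode is $O(\epsilon e^{-c|\xi|^{1/\sigma}})$ for $|\xi|\ge C'T_0$, with constants depending on $N$. Therefore $\|\bar\omega(T_0)\|_{\mathcal G^{\lambda,s}}\lesssim\epsilon\,e^{O(T_0^s)}\lap\epsilon$, because $s\sigma'<1$. \qed

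\end{document}
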